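\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\setenumerate{label=\rm(\roman*),leftmargin=*}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathcal{T}}
\newcommand\Bc{\overline{B}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\tr{\operatorname{tr}}
\newcommand\spt{\operatorname{spt}}
\newcommand\df{\operatorname{def}}
\newcommand{\spr}[2]{\langle#1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exm}[thm]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Tangent fields and exact sets of directional non-differentiability of Lipschitz functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

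\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that $E\subset\R^n$ is precisely the set of points at which some real-valued Lipschitz function has no directional derivative if and only if $E$ is a purely unrectifiable $G_{\delta\sigma}$ set. This extends Zahorski's theorem to every dimension and answers a question of Maleva and Preiss. More generally, for $m>k$ the sets of points at which a Lipschitz map $\R^n\to\R^m$ is differentiable along no $(k+1)$-dimensional subspace are exactly the $G_{\delta\sigma}$ sets admitting a $k$-dimensional tangent field. The description fails whenever $m\le k$. We also construct a purely unrectifiable $G_\delta$ set that is not the set of points of non-differentiability of any real-valued Lipschitz function.
\end{abstract}

\section{Introduction and main results}

Zahorski \cite{Z} proved that the sets of points of non-differentiability of Lipschitz functions on the real line are exactly the Lebesgue null $G_{\delta\sigma}$ sets; see also \cite{FP}. In higher dimensions most work concerns a weaker question: which sets are \emph{contained} in a set of non-differentiability? Preiss \cite{P} found null sets in the plane that contain a point of differentiability of every real-valued Lipschitz function. Such sets can be compact and one-dimensional \cite{DoM}, and null sets with the analogous property exist for maps $\R^n\to\R^m$ whenever $m<n$ \cite{PS}. Alberti, Cs\"ornyei and Preiss \cite{ACP0,ACP1} discovered that for large enough $m$ containment is governed by the existence of a tangent field. The corresponding questions for measures were settled in \cite{AM,DR}, and those for typical Lipschitz functions were studied in \cite{Me,DyM}.

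To pass from containment to equality one has to produce differentiability at every point outside the given set. Maleva and Preiss did this for countable unions of closed cone unrectifiable sets \cite[Corollary~1.11]{MP}. Using \cite{CPT}, they also showed that the main step of Zahorski's proof, which treats $G_\delta$ sets, becomes false in the plane even for uniformly purely unrectifiable sets \cite[Example~4.2]{MP}. They asked whether every uniformly purely unrectifiable $G_{\delta\sigma}$ set is nevertheless the exact set of points at which a real-valued Lipschitz function is non-differentiable in all directions \cite[Section~4]{MP}.

We show that it is, and we obtain the exact description for every dimension of the tangent field, with the least possible dimension of the target. The results are proved in Section~\ref{proofs} from the lemmas of Section~\ref{lemmas}. Two examples in Section~\ref{examples} show that they are sharp.

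\begin{dfn}
A map $f:\R^n\to\R^m$ is \emph{differentiable at $x$ along} a linear subspace $V$ if the map $V\ni y\mapsto f(x+y)$ is differentiable at $0$. For $0\le k<n$ we denote by $N_k(f)$ the set of points at which $f$ is differentiable along no subspace of dimension $k+1$.
\end{dfn}

Thus $N_0(f)$ is the set of points at which $f$ has no directional derivative, and $N_{n-1}(f)$ is the set of points of non-differentiability of $f$.

\begin{dfn}\label{tf}
A \emph{$k$-dimensional tangent field} of a Borel set $E$ in a Euclidean space is a Borel map $\tau$ assigning to each $x\in E$ a linear subspace of dimension at most $k$, such that every Lipschitz curve $\gamma$ satisfies $\gamma'(t)\in\tau(\gamma(t))$ for almost every $t\in\gamma^{-1}(E)$. We write $E\in\T_k$ if $E$ is Borel and admits such a field.
\end{dfn}

The class $\T_k$ is closed under countable unions and Borel subsets. By Fubini's theorem its members in $\R^n$ are Lebesgue null when $k<n$. The class $\T_0$ consists of the \emph{purely unrectifiable} Borel sets, those meeting every $C^1$ curve in a set of length zero. For recent work on tangent fields see \cite{DES,Ta}.

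\begin{rmk}
The definition in \cite{ACP1,MP} asks instead that for every circular cone $C$ the set $\{x:\tau(x)\cap C=\{0\}\}$ has $C$-width zero. This means that it has open neighbourhoods meeting all curves with derivative in $C$ in uniformly small length. Although we will not use this, the two definitions give the same Borel sets. One implication follows from a theorem of M\'ath\'e (Lemma~\ref{mathe}). For the other, enclose the above sets, for $C$ in a countable dense family of cones, in $G_\delta$ sets $N_C$ of $C$-width zero, and choose in a Borel way a $k$-plane meeting non-trivially every $C$ with $x\notin N_C$. In particular, purely unrectifiable Borel sets are the same as uniformly purely unrectifiable Borel sets.
\end{rmk}

Our main result is the following.

\begin{thm}\label{main}
Let $0\le k<n$ and $m\ge k+1$. A set $E\subset\R^n$ equals $N_k(f)$ for some Lipschitz $f:\R^n\to\R^m$ if and only if $E$ is a $G_{\delta\sigma}$ set admitting a $k$-dimensional tangent field.
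\end{thm}

The non-differentiability we obtain is of a strong kind. Call a linear map $\Lambda$ a \emph{blow-up} of $f$ at $x$ if
\[
\liminf_{r\searrow0}\ \sup_{\|y\|\le r}\frac{\|f(x+y)-f(x)-\Lambda y\|}{r}=0 .
\]

\begin{thm}\label{precise}
Let $0\le k<n$ and let $E\in\T_k$ be a $G_{\delta\sigma}$ subset of $\R^n$. Then there is a $1$-Lipschitz map $f:\R^n\to\R^{k+1}$ such that
\begin{enumerate}
\item at every $x\notin E$, $f$ is differentiable along some subspace of dimension $k+1$;
\item for every $x\in E$ there is $c>0$ such that, for every subspace $V$ of dimension $k+1$, $f$ has blow-ups $\Lambda_1,\Lambda_2$ at $x$ with $\|(\Lambda_1-\Lambda_2)|_V\|\ge c$.
\end{enumerate}
If $E$ is $G_\delta$, we may take $c$ depending only on $n$.
\end{thm}

For $k=0$ these are statements about real-valued functions, and they answer the question of Maleva and Preiss. We write $D^+f(x;y)$ and $D_+f(x;y)$ for the upper and lower limits of $(f(x+ty)-f(x))/t$ as $t\searrow0$.

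\begin{cor}\label{scalar}
A set $E\subset\R^n$ is the set of points at which some Lipschitz $f:\R^n\to\R$ has no directional derivative if and only if it is a purely unrectifiable $G_{\delta\sigma}$ set. If $E$ is purely unrectifiable and $G_\delta$, we may also require that $\Lip(f)\le1$ and
\[
D^+f(x;y)-D_+f(x;y)\ge c\|y\|\qquad(x\in E,\ y\in\R^n),
\]
where $c>0$ depends only on $n$.
\end{cor}

For $n=1$ this is Zahorski's theorem. The construction also gives a containment statement of the kind announced in \cite{ACP1}, which we use in the first example.

\begin{cor}\label{hull}
Let $0\le k<n$. Every $Y\subset\R^n$ from $\T_k$ is contained in a $G_\delta$ set $E\in\T_k$ such that $E\subset N_k(f)$ for some Lipschitz $f:\R^n\to\R^{k+1}$.
\end{cor}

Example~\ref{target}, a consequence of \cite{PS}, shows that Theorem~\ref{main} fails for every $m\le k$. Example~\ref{holes} shows that the single direction of differentiability outside $E$ in Corollary~\ref{scalar} cannot be improved to two. It gives a purely unrectifiable $G_\delta$ set $E$ such that every real-valued Lipschitz function having derivatives in two independent directions at each point outside $E$ is differentiable somewhere in $E$. Consequently, for $n\ge2$ the sets $N_{n-1}(f)$ of real-valued Lipschitz functions cannot be described as the $G_{\delta\sigma}$ sets satisfying a condition inherited by subsets. We do not solve the separate problem, posed in \cite{MP}, of describing geometrically the subsets of these sets.

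The main new step is Lemma~\ref{clean}. The width functions of Alberti, Cs\"ornyei and Preiss give a small map whose derivative is non-trivial on an open set $H\supset E$, but which has uncontrolled singularities outside $H$. The set where these singularities are too bad again belongs to $\T_k$, so we correct the map near that set too, and repeat. Two devices make the repetition converge. Each correction consists of many thin layers, so it is almost affine on every ball. It is also constructed around the graph of the map being corrected, so it multiplies the increments of that map by a contraction $I-S$. At any given point, either the traces of the matrices $S$ have a large sum, which is an open condition and lets us add the point to $H$, or the product of the contractions converges and differentiability survives in the limit.

\section{Technical lemmas}\label{lemmas}

We fix $0\le k<n$ and put $d:=k+1$. We use $\|\cdot\|$ for Euclidean and operator norms, and $|A|$ for the measure of $A\subset\R$. A \emph{contraction} is a $d\times d$ matrix of norm at most one, and $\mathcal P$ is the set of symmetric positive semidefinite $d\times d$ matrices. A \emph{coordinate projection} is a map to $\R^d$ that selects $d$ of the coordinates, in their natural order. We write $N_k(F,g)$ for $N_k$ of the pair $(F,g)$.

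For an open $G\subset\R^N$ let $\rho_G(x):=\min(1,\dist(x,\R^N\setminus G))$. A \emph{gauge} of $G$ is a function that is continuous and positive on $G$ and zero elsewhere. If $\|u\|\le\rho_G^2$, then $u'=0$ at every point outside $G$. If in addition $u$ is locally Lipschitz on $G$ with bounded derivative, then it is Lipschitz on $\R^N$.

\begin{lem}\label{aux}
Let $G\subset\R^N$ be open and $\eps>0$.
\begin{enumerate}
\item\label{aux1} Suppose $u$ is Lipschitz, $\mathcal K$ is a compact convex set of linear maps, $u'\in\mathcal K$ a.e.\ on $G$, and $\omega$ is a gauge of $G$. Then there is a Lipschitz $\tilde u$ with $\|\tilde u-u\|\le\min(\omega,\rho_G^2)$ that is $C^\infty$ on $G$ and satisfies $\dist(\tilde u',\mathcal K)\le\eps$ there.
\item\label{aux2} Suppose $Z\subset G$ has empty interior and $T$ is a continuous matrix-valued map on $G$. Then there is an open $G'$ with $Z\subset G'\subset G$ such that, whenever $B(x,r)\subset G'$, we have $r\le\eps$, $\Bc(x,r)\subset G$ and $\|T-T(x)\|\le\eps$ on $\Bc(x,r)$.
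\end{enumerate}
\end{lem}

\begin{proof}
Part \ref{aux1} is standard; compare \cite[Lemma~2.2]{MP}. Take a smooth locally finite partition of unity $(\chi_i)$ on $G$ with compact supports and mollifications $u_i$ of $u$. Put $\tilde u=\sum\chi_iu_i$ on $G$ and $\tilde u=u$ elsewhere. Since $\tilde u'=\sum\chi_iu_i'+\sum(u_i-u)\chi_i'$ on $G$, sufficiently fine mollifications work.

For \ref{aux2}, let $R(x)$ be the supremum of those $r\le\eps$ for which $B(x,r)\subset G$ and $T(B(x,r))$ has diameter at most $\eps$. The function $R$ is positive and $1$-Lipschitz on $G$. Take a locally finite open refinement of the cover of $G$ by the balls $B(x,R(x)/8)$. From each of its non-empty members choose a point outside $Z$, and remove the chosen points from $G$. Every $x\in G$ is at distance less than $R(x)$ from a removed point, as required.
\end{proof}

For a Lipschitz map $f$ and a subspace $V\ne\{0\}$ put
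\[
\df_f(x,V):=\inf_\Lambda\ \limsup_{V\ni y\to0}\frac{\|f(x+y)-f(x)-\Lambda y\|}{\|y\|},
\]
where $\Lambda$ runs over linear maps. This is a seminorm in $f$, bounded by $\Lip(f)$. The infimum is attained, so it vanishes exactly when $f$ is differentiable at $x$ along $V$. Rotating $V$ by $R$ changes it by at most $\Lip(f)\|R-I\|$, so it is continuous in $V$.

The next lemma contains the necessity part of Theorem~\ref{main}. The existence of a tangent field of $N_k(g)$ is due to \cite{ACP1}; we give a proof that also yields the assertion about graphs.

\begin{lem}\label{graph}
Let $g:\R^n\to\R^m$ be Lipschitz. Then $N_k(g)$ is a $G_{\delta\sigma}$ set and belongs to $\T_k$. If $Z\subset\R^n$ belongs to $\T_k$, so does $\{(x,g(x)):x\in Z\}$.
\end{lem}

\begin{proof}
For fixed $V$, $\Lambda$ and $c$, the points at which the upper limit in the definition of $\df_g$ is at least $c$ form a $G_\delta$ set. Intersecting over countable dense sets of $V$ and $\Lambda$, we see that $\{x:\min_{\dim V=d}\df_g(x,V)\ge c\}$ is $G_\delta$. Hence $N_k(g)$ is $G_{\delta\sigma}$.

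For $b=(v,w)\in\R^n\times\R^m$ let
\[
D_x(b):=\liminf_{t\searrow0}\|g(x+tv)-g(x)-tw\|/t .
\]
This is Borel in $x$ and uniformly Lipschitz in $b$. Let $L(x)$ be the linear space of those $a$ for which $D_x(b+sa)=D_x(b)$ for all $b$ and all $s\in\R$. It is the zero set of $\sup_{b,\,|s|\le1}|D_x(b+sa)-D_x(b)|$, a function Borel in $x$ and continuous in $a$. So $\{x:L(x)\cap K\ne\emptyset\}$ is Borel for every compact $K$, and $L$ is Borel.

Suppose $(v,w)\in L(x)$ and $w'$ is a cluster point of $(g(x+tv)-g(x))/t$ as $t\searrow0$. Then $0=D_x(v,w')=D_x(0,w'-w)=\|w'-w\|$. Since $g$ is Lipschitz, it follows that $g$ is differentiable at $x$ along the projection $V(x)$ of $L(x)$ to $\R^n$, and $L(x)$ is the graph of this derivative.

We claim that $(\gamma',(g\circ\gamma)')\in L(\gamma)$ a.e.\ for every Lipschitz curve $\gamma$. For rational $b=(v,w)$ and rational $c,r>0$ consider the closed set
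\[
A=\{x:\|g(x+tv)-g(x)-tw\|\ge ct\text{ for }0<t<r\}.
\]
Almost every $t_0$ is a density point of each set $\gamma^{-1}(A)$ that contains it, and is such that $a=(\gamma'(t_0),(g\circ\gamma)'(t_0))$ exists. Put $x=\gamma(t_0)$. If $D_x(b)>c$, then $x\in A$ for some $r$. Given $s\in\R$, we find for $t\searrow0$ points $x_t=\gamma(t_0+st+o(t))\in A$. They satisfy $(x_t,g(x_t))=(x,g(x))+sta+o(t)$, so the inequality defining $A$ gives $D_x(b+sa)\ge c$. Thus $D_x(b+sa)\ge D_x(b)$ for rational $b$, and hence for all $b$. Replacing $(b,s)$ by $(b+sa,-s)$ gives equality, which proves the claim.

It follows that $V(x)$ is a $k$-dimensional tangent field of $N_k(g)$. If $\tau$ is one of $Z$, then $L(x)\cap(\tau(x)\times\R^m)$ is one of the graph over $Z$, because a Lipschitz curve $(\gamma,\eta)$ satisfies $\eta'=(g\circ\gamma)'$ a.e.\ on $\{\eta=g\circ\gamma\}$.
\end{proof}

The following result is due to M\'ath\'e and is reported in \cite[Section~1]{MP}. As we know of no published proof, we include one, without any claim of novelty. It uses a variant of the measure game of \cite{MS}. For $Z\subset\R\times\R^{N-1}$ and a map $\gamma$ into $\R^{N-1}$ put $T_\gamma(Z):=|\{t:(t,\gamma(t))\in Z\}|$.

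\begin{lem}\label{mathe}
Let $0<K<K'$ and let $Z\subset\R\times\R^{N-1}$ be a Borel set with $T_\gamma(Z)=0$ for every $K'$-Lipschitz $\gamma$. Then for every $\eps>0$ there is an open $O\supset Z$ with $T_\gamma(O)\le\eps$ for every $K$-Lipschitz $\gamma$.
\end{lem}

\begin{proof}
By countable subadditivity and translation we may assume $Z\subset W:=(0,1)\times B(0,1)$. Let $\delta<\min(1,\eps/3)$ be the reciprocal of a positive integer. Choose finite sets $X_0\subset X_1\subset\cdots$ such that $X_j$ is $\delta(K'-K)8^{-j-1}$-dense in $\Bc(0,1+2K')$. A \emph{$j$-segment} is the graph of a $K'$-Lipschitz affine map on a dyadic subinterval of $[0,1]$ of length $2^{-j}$, with end values in $X_j$. A \emph{splitting} of it is a broken line with the same endpoints made of two $(j+1)$-segments.

Consider the following game. Player II chooses a $0$-segment $\sigma_0$, which gets the label $m_0=\delta$. Given $\sigma_j$ with label $m_j$, Player II chooses a splitting of $\sigma_j$, and loses if there is none. Player I labels its two segments by numbers from $[0,1]\cap\delta2^{-j-1}\Z$ whose mean is at most $m_j+\delta2^{-j-1}$. Player II then selects one of the two segments as $\sigma_{j+1}$. All later segments lie within $(1+K')2^{-j}$ of the left endpoint of $\sigma_j$, so an infinite play has a limit point $z$, which depends continuously on the play. Player II wins if $z\in Z$ and $m_j<1$ for all $j$. Each move has finitely many options and the payoff is Borel, so one of the players has a winning strategy by Martin's theorem \cite{Ma}.

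Suppose it is Player II. The limit points of the plays following this strategy form a compact subset of $Z$. By the Arzel\`a--Ascoli theorem and our hypothesis, this set has an open neighbourhood $O$ with $T_\gamma(O)\le\delta$ for all $K'$-Lipschitz $\gamma$ on $[0,1]$. Let $v(\sigma)$ be the supremum of the proportion of time spent in $O$ by $K'$-Lipschitz graphs with the same endpoints as $\sigma$. Then $v(\sigma_0)\le\delta$, and the mean of $v$ over a splitting of $\sigma$ is at most $v(\sigma)$. So Player I may use as labels the values of $v$, rounded up. Since $z\in O$, eventually $\sigma_j\subset O$ and $m_j=1$, a contradiction.

Hence Player I has a winning strategy. Call a position \emph{low} if it follows this strategy and all its $m_i$ are less than $1$. The limit points of the infinite plays with only low positions form a compact set $C$ disjoint from $Z$. We show that $O:=W\setminus C$ works. Let $m(\sigma)$ be the least label of $\sigma$ in a low position ending with $\sigma$, and $m(\sigma)=1$ if there is no such position. By the rules, the mean of $m$ over any splitting of a $j$-segment $\sigma$ is at most $m(\sigma)+\delta2^{-j-1}$.

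Let $\gamma$ be $K$-Lipschitz on $[0,1]$ with graph meeting $W$. For $j=0,1,\dots$ in turn, move its values at the not yet treated points of $2^{-j}\Z\cap[0,1]$ into $X_j$, by adding tent functions of half-width $\delta4^{-j-1}$ and slope at most $(K'-K)2^{-j-1}$. The limit $\tilde\gamma$ is $K'$-Lipschitz and equals $\gamma$ outside a set of measure at most $\delta$. Its chord $\sigma_j(t)$ over the dyadic interval of length $2^{-j}$ containing $t$ is a $j$-segment, and $\int_0^1m(\sigma_j(t))\,dt\le2\delta$. By Fatou's lemma, for $t$ outside a set of measure at most $2\delta$ infinitely many $\sigma_j(t)$ end a low position. For such $t$, K\"onig's lemma gives $(t,\tilde\gamma(t))\in C$. So $T_\gamma(O)\le3\delta$.
\end{proof}

We now build a single layer of our corrections. The functions $\psi$ in the proof are the width functions of Alberti, Cs\"ornyei and Preiss; compare \cite[Lemma~2.4]{MP}.

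\begin{lem}\label{layer}
For every $\alpha\in(0,1]$ there is an integer $q\ge1$ with the following property. Suppose $N>d$, $P:\R^N\to\R^d$ is a coordinate projection, $G\subset\R^N$ is open with gauge $\omega$, and $Z\subset G$ belongs to $\T_k$. Then there are $u:\R^N\to\R^d$, an open set $H$ and a continuous $S:H\to\mathcal P$ such that
\begin{enumerate}
\item $Z\subset H\subset G$, $\|u\|\le\omega$ and $\Lip(u)\le4q$;
\item on $H$ the map $u$ is $C^\infty$, $1\le\tr S\le q$ and $\|u'-SP\|\le4\alpha\tr S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu_1,\dots,\nu_q$ be $\alpha/4$-dense in the unit sphere of $\R^d$, let $e_i=P^*\nu_i$, and let $\tau$ be a $k$-dimensional tangent field of $Z$. Since $P\tau(z)\ne\R^d$, the Borel sets
\[
Z_i:=\{z\in Z:|\spr{e_i}{a}|\le\alpha\|a\|/4\text{ for all }a\in\tau(z)\}
\]
cover $Z$. Fix $i$ and write points as $(t,\xi)$, where $t$ is the coordinate along $e_i$ and $\xi\perp e_i$. A tangent vector $a=(1,\gamma')$ of a $2/\alpha$-Lipschitz graph has $\spr{e_i}a=1$ and $\|a\|\le3/\alpha$, so $T_\gamma(Z_i)=0$. Given $\delta>0$, Lemma~\ref{mathe} provides an open $O\supset Z_i$ with $T_\gamma(O)\le\delta$ whenever $\Lip(\gamma)\le1/\alpha$. Put
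\[
\psi(t,\xi):=\sup\bigl(|\{s\le t+\lambda:(s,\gamma(s))\in O\}|-\lambda\bigr),
\]
the supremum being over $\lambda\ge0$ and $1/\alpha$-Lipschitz $\gamma$ with $\gamma(t+\lambda)=\xi$.

Clearly $0\le\psi\le\delta$. Continuing $\gamma$ affinely shows that $\psi(t',\xi')\ge\psi(t,\xi)$ when $\|\xi'-\xi\|\le(t'-t)/\alpha$. Replacing $\lambda$ by $\lambda+r$ shows that $\psi(t+r,\xi)\le\psi(t,\xi)+r$ for $r>0$. Equality holds here if $[t,t+r]\times\{\xi\}\subset O$: replace $\lambda$ by $\max(\lambda-r,0)$ and continue $\gamma$ as a constant. Hence $\psi$ is Lipschitz, $0\le\partial_t\psi\le1$ and $\|\nabla_\xi\psi\|\le\alpha\,\partial_t\psi$ a.e., and $\partial_t\psi=1$ on $O$.

Let $(\chi_p)$ be a smooth locally finite partition of unity on $G$ with compact supports. Take $O_p,\psi_p$ as above for numbers $\delta_p$ so small that $\sum_p\delta_p\sup\|\nabla\chi_p\|\le\alpha/q$ and $2q\delta_p\le\min(\omega,\rho_G^2)$ on $\spt\chi_p$. Put $\varphi_i=\sum_p\chi_p\psi_p$ and $a_i=\sum_p\chi_p\partial_t\psi_p$. Then $\varphi_i$ is Lipschitz, and almost everywhere
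\[
0\le a_i\le1,\qquad\|\nabla\varphi_i-a_ie_i\|\le\alpha a_i+\alpha/q .
\]
Also, $a_i=1$ on the open set $H_i:=G\setminus\bigcup_p(\spt\chi_p\setminus O_p)$, which contains $Z_i$.

Let $u_0=\sum_i\varphi_i\nu_i$, $S_0=\sum_ia_i\nu_i\otimes\nu_i$ and $H=\bigcup_iH_i$. Then $\|u_0\|\le\omega/2$ and $\|u_0'-S_0P\|\le\alpha\tr S_0+\alpha$ a.e., so $\Lip(u_0)\le3q$. Almost everywhere on $H$, $u_0'$ lies in the compact convex set of those $\Lambda$ for which some $S\in\mathcal P$ has $1\le\tr S\le q$ and $\|\Lambda-SP\|\le2\alpha\tr S$. Smoothing $u_0$ on $H$ by Lemma~\ref{aux}\ref{aux1}, we get $u$ that satisfies (i) and has the same property, with $3\alpha$, at every point of $H$. A matrix $S$ that works at a point works with $4\alpha$ in a neighbourhood. The conditions on $S$ are convex, so a partition of unity gives a continuous choice.
\end{proof}

Superposing many layers gives control on every ball, including those that meet the boundary of $H$.

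\begin{lem}\label{gradual}
Suppose $g:\R^n\to\R^d$ is Lipschitz, $G\subset\R^n$ is open with gauge $\omega$, $Z\subset G$ belongs to $\T_k$, and $\eps>0$. Then there are $w:\R^n\to\R^d$ with $\|w\|\le\omega$ and matrices $S(x,r)\in\mathcal P$, for $x\in\R^n$ and $r\ge0$, such that
\begin{enumerate}
\item\label{g1} $\tr S(x,r)\le\tr S(x,0)\le1$, and for each $x$ we have $S(x,r)=S(x,0)$ for all sufficiently small $r$;
\item\label{g2} $\tr S(\cdot,0)$ is lower semicontinuous, zero outside $G$, and at least $\frac12$ on $Z$;
\item\label{g3} $\|w(y)-w(x)-S(x,r)(g(y)-g(x))\|\le\eps r$ whenever $\|y-x\|\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove the statement in $\R^N$, $N=n+d$, with $g$ replaced by the projection $P$ to the last $d$ coordinates. Let $\alpha=\min(\eps,1)/12$, take $q$ from Lemma~\ref{layer}, and put $\delta=\alpha/q$, $G_1=G$ and $T_0=0$.

Suppose we have an open $G_l\subset G$ and a continuous $T_{l-1}:G_l\to\mathcal P$ with $\tr T_{l-1}<\frac12$. Lemma~\ref{layer}, applied to $Z\cap G_l\subset G_l$ with the gauge $2^{-l}\min(\omega,\alpha\rho_{G_l})$, gives $u_l$, $H_l$ and $S_l$. On $H_l$ put $T_l=T_{l-1}+\delta S_l$. Obtain $G_{l+1}$ by applying Lemma~\ref{aux}\ref{aux2} to the open set $\{z\in H_l:\tr T_l(z)<\frac12\}$, the part of $Z$ lying in it, the map $T_l$ and the number $\alpha$. On $H_l$ we have $l\delta\le\tr T_l\le1$, so $G_l$ is empty for large $l$, and we stop there.

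Let $w=\delta\sum_lu_l$. Put $S(z,r)=T_l(z)$ for the largest $l$ with $\Bc(z,r)\subset H_l$, and $S(z,r)=0$ if there is no such $l$. Then \ref{g1} is clear, and $\tr S(\cdot,0)=\delta\sum_l\mathbf 1_{H_l}\tr S_l$ is lower semicontinuous. If $z\in Z$ and $l$ is the last index with $z\in G_l$, then $z\in H_l$ and $\tr T_l(z)\ge\frac12$. This proves \ref{g2}.

For \ref{g3}, let $B=\Bc(z,r)$ and let $l$ be the largest index with $B\subset G_l$, or $l=0$ if there is none. For $i>l$ we have $\rho_{G_i}\le2r$ on $B$, so these layers together contribute at most $4\alpha r$ to any increment of $w$ in $B$. This settles the case $l=0$. If $l\ge1$, the layer $\delta u_l$ contributes at most $4\alpha r$ to an increment from $z$. On $B$ the derivative of $\delta\sum_{i<l}u_i$ is within $4\alpha\tr T_{l-1}\le2\alpha$ of $T_{l-1}P$, hence within $3\alpha$ of $T_{l-1}(z)P$. Finally, $S(z,r)$ is either $T_{l-1}(z)$ or $T_l(z)$, and these differ by at most $\alpha$. The total error is at most $12\alpha r$.

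For general $g$ put $L=1+\Lip(g)$. By Lemma~\ref{graph} the graph of $g$ over $Z$ belongs to $\T_k$. Apply the case just proved to this graph, the open set $G\times\R^d$, the gauge $(x,y)\mapsto\omega(x)$ and the number $\eps/L$. If $\hat w$ and $\hat S$ are the result, take
\[
w(x)=\hat w(x,g(x)),\qquad S(x,r)=\hat S\bigl((x,g(x)),Lr\bigr).\qedhere
\]
\end{proof}

The next lemma is the central step. Its last assertion holds at every point of $G\setminus H$. It also involves an auxiliary map $F$, which will let us keep a common subspace of differentiability for countably many maps.

\begin{lem}\label{clean}
Suppose $\pi:\R^n\to\R^d$ is a coordinate projection, $F$ is a Lipschitz map of $\R^n$ to a Euclidean space, $G\subset\R^n$ is open with gauge $\omega$, $Z\subset G$ belongs to $\T_k$, and $\eps>0$. Then there are a Lipschitz $u:\R^n\to\R^d$, an open set $H$ and contractions $C(x)$, $x\in\R^n$, such that
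\begin{enumerate}
\item\label{c1} $Z\subset H\subset G$, $\|u\|\le\omega$, and $u$ is $C^\infty$ on $H$;
\item\label{c2} $\|u'-(I-C)\pi\|\le\eps$ almost everywhere on $\R^n$ and everywhere on $H$;
\item\label{c3} on $H$ the map $C$ is continuous and $\tr(I-C)\ge\frac12$;
\item\label{c4} at every point of $G\setminus H$ the pair $(F,u)$ is differentiable along some subspace of dimension $d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta=\eps/3$ and $g_0=\pi$. Given a Lipschitz $g_{j-1}$, the set
\[
Z_j:=Z\cup\bigl(G\cap N_k(F,g_{j-1})\bigr)
\]
belongs to $\T_k$ by Lemma~\ref{graph}. Apply Lemma~\ref{gradual} to $g_{j-1}$, $G$ and $Z_j$, with the gauge $2^{-j-1}\omega$ and the error $2^{-j}\eta$. This gives $w_j$ and $S_j$, and $g_j:=g_{j-1}-w_j$ is Lipschitz. The maps $g_j$ converge pointwise to some $g$ with $\|g-\pi\|\le\omega/2$.

Each $I-S_j(x,r)$ is a contraction with determinant between $0$ and $\exp(-\tr S_j(x,r))$. For $i\ge0$ let $C_i(x,r)$ be a cluster point, as $j\to\infty$, of the products
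\begin{equation}\label{prod}
(I-S_j(x,r))\cdots(I-S_{i+1}(x,r)).
\end{equation}
Iterating Lemma~\ref{gradual}\ref{g3} and letting $j\to\infty$, we get
\begin{equation}\label{incr}
\|g(y)-g(x)-C_i(x,r)(g_i(y)-g_i(x))\|\le2^{-i}\eta r\qquad(\|y-x\|\le r).
\end{equation}
With $i=0$ this shows that $g$ is Lipschitz. Put
\[
H:=\Bigl\{x:\sum_j\tr S_j(x,0)>d\Bigr\}.
\]
By Lemma~\ref{gradual}\ref{g2} this set is open and $Z\subset H\subset G$.

Suppose $g'(x)$ exists, and let $C$ be a cluster point of $C_0(x,r)$ as $r\searrow0$. Then $C$ is a contraction, and $\|g'(x)-C\pi\|\le\eta$ by \eqref{incr}. If $x\in H$, then $\sum_j\tr S_j(x,r)>d$ for small $r$, so $|\det C|\le e^{-d}$. In this case the least singular value of $C$ is at most $e^{-1}$, and hence $C$ lies in the compact convex set
\[
\mathcal C:=\{C:\|C\|\le1,\ \tr C\le d-\tfrac12\}.
\]

Now let $x\in G\setminus H$. Since $\|S_j(x,r)\|\le\tr S_j(x,0)$ and these traces are summable, the products \eqref{prod} converge uniformly in $r\ge0$. By Lemma~\ref{gradual}\ref{g1}, $C_i(x,r)\to C_i(x,0)$ as $r\searrow0$. Summability also shows that $x$ belongs to only finitely many $Z_j$. So for all large $i$ the pair $(F,g_i)$ is differentiable at $x$ along a $d$-dimensional subspace $V_i$, and \eqref{incr} with $r=\|y-x\|$ gives
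\[
\df_{(F,g)}(x,V_i)\le2^{-i}\eta .
\]
Hence $(F,g)$ is differentiable at $x$ along any cluster point of the $V_i$.

Finally, smooth $g$ on $H$ by Lemma~\ref{aux}\ref{aux1}. We get $\tilde g$ with $\|\tilde g-g\|\le\min(\omega/2,\rho_H^2)$ and $\dist(\tilde g',\mathcal C\pi)\le2\eta$ on $H$. A partition of unity gives a continuous $C:H\to\mathcal C$ with $\|\tilde g'-C\pi\|\le3\eta$. At every point outside $H$ the map $\tilde g-g$ has derivative zero, so what we proved there for $g$ holds for $\tilde g$. Thus $u:=\pi-\tilde g$ has the required properties.
\end{proof}

When Lemma~\ref{clean} is used repeatedly, we do not control the contractions $C$. The following elementary fact lets us keep the derivatives bounded and still make them oscillate.

\begin{lem}\label{matrix}
There is a finite family $\mathcal M$ of $2$-Lipschitz maps from the set of contractions to $d\times d$ matrices such that, for every contraction $A$,
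\begin{enumerate}
\item\label{m1} $\|M(A)\|\le\frac12$ and $\|A-M(A)\|\le\frac12$ for all $M\in\mathcal M$;
\item\label{m2} for some $M\in\mathcal M$ the least singular value of $M(A)$ is at least $\frac18$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ run over a finite $\frac12$-dense subset of the orthogonal group, and put
\[
M_B(A)=\tfrac12A+\tfrac14(I-AA^*)B(I-A^*A).
\]
These maps are $\frac32$-Lipschitz. Write $A=U\Sigma V^*$ with $U,V$ orthogonal and $\Sigma$ diagonal with entries $s_i\in[0,1]$. For unit vectors $x,y$,
\[
\bigl|\spr{(A\pm\tfrac12(I-AA^*)B(I-A^*A))Vx}{Uy}\bigr|
\le\sum_i\bigl(s_i+\tfrac12(1-s_i^2)^2\bigr)\frac{x_i^2+y_i^2}2\le1,
\]
which is \ref{m1}. For $B=UV^*$ the singular values of $M_B(A)$ are $\frac12s_i+\frac14(1-s_i^2)^2\ge\frac14$. Changing $B$ by at most $\frac12$ changes them by at most $\frac18$, which gives \ref{m2}.
\end{proof}

We can now prove our substitute for the main step of Zahorski's argument.

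\begin{lem}\label{gdelta}
There is $c>0$, depending only on $n$, with the following property. Suppose $Y\subset\R^n$ belongs to $\T_k$, $Q\subset\R^n$ is $G_\delta$, and $F$ is a Lipschitz map of $\R^n$ to a Euclidean space. Then there are a $G_\delta$ set $E$ with $Y\cap Q\subset E\subset Q$ and a $1$-Lipschitz $h:\R^n\to\R^d$ such that
\begin{enumerate}
\item\label{d1} $h$ is differentiable at every point of $Y\setminus E$;
\item\label{d2} $N_k(F,h)\subset N_k(F)\cup E$;
\item\label{d3} for every $x\in E$ and every $d$-dimensional subspace $V$, $h$ has blow-ups $\Lambda_1,\Lambda_2$ at $x$ with $\|(\Lambda_1-\Lambda_2)|_V\|\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $Q=\bigcap_{j\ge1}U_j$ with $U_j$ open, and let $\eps_j=2^{-j}$. Let $(\pi_j,M_j)_{j\ge1}$ be a periodic sequence whose period consists of one \emph{block} for each coordinate projection $\pi$ of $\R^n$. Within this block $\pi_j=\pi$ and $M_j$ runs through $\mathcal M$.

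We construct open sets $G_j$, Lipschitz maps $h_j$ and, for each $\pi$, contractions $A_j^\pi(x)$, so that on $G_{j+1}$ the map $h_j$ is $C^\infty$ and all $A_j^\pi$ are continuous. Start with $G_1=U_1$, $h_0=0$ and $A_0^\pi=0$. At step $j$ choose a $C^\infty$ matrix field $R_j$ on $G_j$ with $\|R_j-M_j(A_{j-1}^{\pi_j})\|\le\eps_j$; in particular $\|R_j\|\le1$. Apply Lemma~\ref{clean} to $\pi_j$, $F$, $G_j$, $Y\cap G_j$ and $\eps_j$, with the gauge $\eps_j\rho_{G_j}^2/(1+\|R_j'\|)$. This gives $u_j$, $H_j$ and $C_j$. On $G_j$ put
\[
h_j=h_{j-1}-R_ju_j,\qquad
A_j^{\pi_j}=A_{j-1}^{\pi_j}-M_j(A_{j-1}^{\pi_j})(I-C_j).
\]
Make no change outside $G_j$, or to $A^\pi$ for $\pi\ne\pi_j$. By Lemma~\ref{matrix}\ref{m1} the new matrices are contractions. Obtain $G_{j+1}$ by applying Lemma~\ref{aux}\ref{aux2} to $H_j\cap U_{j+1}$, the part of $Y$ lying in it, the map $h_j'$ and the number $\eps_j$.

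By Lemma~\ref{clean}\ref{c2} and the choice of the gauge, $h_j$ is Lipschitz and
\begin{equation}\label{jump}
\bigl\|h_j'-h_{j-1}'-(A_j^{\pi_j}-A_{j-1}^{\pi_j})\pi_j\bigr\|\le4\eps_j
\end{equation}
almost everywhere on $\R^n$ and everywhere on $H_j$. Summing gives $\|h_j'-\sum_\pi A_j^\pi\pi\|\le4$ a.e., so $\Lip(h_j)\le L:=\binom nd+4$. The maps $h_j$ converge to an $L$-Lipschitz map $h$, and
\begin{equation}\label{tail}
\|h-h_j\|\le\rho_{G_{j+1}}^2\qquad(j\ge0).
\end{equation}
The set $E:=\bigcap_jG_j$ satisfies $Y\cap Q\subset E\subset Q$.

If $x\notin G_1$, then $h'(x)=0$. Let $x\in G_j\setminus G_{j+1}$. By \eqref{tail}, $h$ differs from $h_{j-1}-R_ju_j$ by a map with derivative zero at $x$, while $h_{j-1}$ and $R_j$ are smooth near $x$. If $x\in H_j$, and in particular if $x\in Y$, it follows that $h$ is differentiable at $x$. If $x\notin H_j$, Lemma~\ref{clean}\ref{c4} shows that $x\notin N_k(F,h)$. This proves \ref{d1} and \ref{d2}.

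Now let $x\in E$ and $r_j=\dist(x,\R^n\setminus G_{j+1})$. The choice of $G_{j+1}$ and \eqref{tail} give $0<r_j\le\eps_j$ and
\[
\|h(x+y)-h(x)-h_j'(x)y\|\le\eps_jr_j+8r_j^2\qquad(\|y\|\le r_j).
\]
So every cluster point of the sequence $h_j'(x)$ is a blow-up of $h$ at $x$.

Put $c_0=1/(32d\,\#\mathcal M)$. We claim that every block belonging to $\pi$ contains an index $j$ with $\|A_j^\pi(x)-A_{j-1}^\pi(x)\|\ge c_0$. Otherwise, throughout the block, $A_j^\pi(x)$ stays within $\frac1{32}$ of its value $A$ before the block. Take $j$ in the block for which $M_j$ satisfies Lemma~\ref{matrix}\ref{m2} at $A$. Then the least singular value of $M_j(A_{j-1}^\pi(x))$ is at least $\frac1{16}$, while $\|I-C_j(x)\|\ge1/(2d)$ by Lemma~\ref{clean}\ref{c3}. The jump at this $j$ is therefore at least $1/(32d)$, a contradiction.

Given $V$, the Cauchy--Binet formula provides $\pi$ with $|\det(\pi|_V)|\ge\binom nd^{-1/2}$. The least singular value of $\pi|_V$ is then at least $1/L$. By the claim and \eqref{jump},
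\[
\limsup_{j\to\infty}\|(h_j'(x)-h_{j-1}'(x))|_V\|\ge c_0/L .
\]
Passing to a subsequence yields two blow-ups that differ on $V$ by at least $c_0/L$. It remains to divide $h$ by $L$, and to let $c$ be the least of the values $c_0/L^2$ for $1\le d\le n$.
\end{proof}

\section{Proofs of main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{precise}]
If $E$ is $G_\delta$, apply Lemma~\ref{gdelta} with $Y=Q=E$ and $F=0$.

In general we follow Zahorski in adding maps that belong to disjoint $G_\delta$ sets. Every $F_\sigma$ set is a countable disjoint union of differences of closed sets, and these are $G_\delta$. So the difference of two $G_\delta$ sets is a countable disjoint union of $G_\delta$ sets, and we may write $E=\bigcup_{i\ge1}E_i$ with $E_i$ disjoint and $G_\delta$.

Choose $h_i$ recursively by Lemma~\ref{gdelta} with $Y=E$, $Q=E_i$ and $F=(h_1,\dots,h_{i-1})$, where $F=0$ for $i=1$. Since $E_i\subset Y$, the set produced by the lemma is $E_i$ itself. Hence $h_i$ is differentiable at every point of $E\setminus E_i$, and by induction
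\[
N_k(h_1,\dots,h_i)\subset E_1\cup\dots\cup E_i .
\]
We may assume $h_i(0)=0$. Then $f:=\sum_i2^{-i}h_i$ is $1$-Lipschitz.

Let $x\notin E$. The $d$-dimensional subspaces along which $(h_1,\dots,h_i)$ is differentiable at $x$ form a non-empty compact set, and these sets decrease with $i$. If $V$ belongs to all of them, then $\df_f(x,V)\le2^{-i}$ for every $i$. So $f$ is differentiable at $x$ along $V$.

Let $x\in E_i$. Every $h_j$ with $j\ne i$ is differentiable at $x$, and the same estimate with $V=\R^n$ shows that $f-2^{-i}h_i$ is differentiable at $x$. Lemma~\ref{gdelta}\ref{d3} now gives (ii) with the constant $2^{-i}c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Necessity is contained in Lemma~\ref{graph}. If a map is differentiable at $x$ along $V$, all its blow-ups at $x$ agree on $V$. So the map from Theorem~\ref{precise} has $N_k(f)=E$. For $m>k+1$ we add zero coordinates.
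\end{proof}

\begin{proof}[Proof of Corollary~\ref{scalar}]
The first statement is Theorem~\ref{main} with $k=0$ and $m=1$. Every blow-up $\Lambda$ of $f$ at $x$ satisfies $D_+f(x;y)\le\Lambda y\le D^+f(x;y)$. So the second statement follows from Theorem~\ref{precise} with $V=\R y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hull}]
Lemma~\ref{gdelta} with $Q=\R^n$ and $F=0$ gives a map $h$ and a $G_\delta$ set $E$ with $Y\subset E\subset N_k(h)$. By Lemma~\ref{graph}, $E\in\T_k$.
\end{proof}

\section{Examples}\label{examples}

The first example shows that the target dimension in Theorem~\ref{main} is optimal.

\begin{exm}\label{target}
For $1\le m\le k<n$ there is a $G_\delta$ set $E\subset\R^n$ from $\T_k$ that is not contained in $N_k(f)$ for any Lipschitz $f:\R^n\to\R^m$.
\end{exm}

\begin{proof}
Preiss and Speight \cite[Theorem~1.1 and Definition~5.3]{PS} prove that there is a null set $N\subset\R$ with the following property. If a Lebesgue null $G_\delta$ set $D\subset\R^{k+1}$ contains the images of $\R^k\times N$ under all affine self-maps of $\R^{k+1}$ with rational coefficients, then every Lipschitz map $\R^{k+1}\to\R^k$ is differentiable at some point of $D$.

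Each of these images lies in a set $\{x:\spr\nu x\in N'\}$, where $\nu\ne0$ and $N'$ is a Borel null set. Such a set has the constant tangent field $\nu^\perp$. By Corollary~\ref{hull} we may therefore take $D\in\T_k$. The set $E=D\times\{0\}\subset\R^n$ is as required.
\end{proof}

The second example shows that, for real-valued functions and $k\ge1$, Theorem~\ref{main} fails even among purely unrectifiable sets, for which containment presents no obstacle.

\begin{exm}\label{holes}
For $n\ge2$ there is a purely unrectifiable $G_\delta$ set $E\subset\R^n$ with the following property. If a Lipschitz $f:\R^n\to\R$ has derivatives in two linearly independent directions at each point outside $E$, then $f$ is differentiable at some point of $E$. In particular, $E\ne N_k(f)$ for all Lipschitz $f:\R^n\to\R$ and all $1\le k<n$.
\end{exm}

We find the point of differentiability by Preiss's method of almost maximal directional derivatives \cite{P}. It rests on the following variant of his mean value lemma.

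\begin{lem}\label{mv}
There is an absolute constant $K\ge1$ with the following property. Suppose $F:\R^n\to\R$ is $3$-Lipschitz, $\|v\|=1$, $|\sigma|\le3$, $0<\ell<r$, $0<\tau\le1$ and $0\le\theta\le\frac12$. Let $\gamma:\R\to\R^n$ be continuous and piecewise affine with $\|\gamma'-v\|\le\theta$. Suppose that for some $b\in\R$ the function $g(t)=F(\gamma(t))-\sigma\spr v{\gamma(t)}-b$ satisfies
\[
|g(t)|\le\tau|t|\qquad(\ell\le|t|\le2r).
\]
Then for all $\xi$ in a subset of $(-\ell,\ell)$ of positive measure, $F$ has a derivative at $x'=\gamma(\xi)$ in the direction $v'=\gamma'(\xi)/\|\gamma'(\xi)\|$, and the numbers
\[
\Gamma=F'(x';v')-\sigma,\qquad
\Delta=\sup_{0<|t|\le r}\frac{|F(x'+tv)-F(x')-\sigma t|}{|t|}
\]
satisfy
\[
|g(0)|/\ell+\Gamma^2+\Delta^2\le K(\Gamma^++\tau+\theta^2).
\]
\end{lem}

\begin{proof}
All integrals are over $(-\ell,\ell)$, and $C$ denotes absolute constants. We have $\Lip(g)\le9$,
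\[
\int|g'|\le2\int(g')^++2\tau\ell\qquad\text{and}\qquad|g(0)|\le\int|g'|+\tau\ell .
\]
Let $D(\xi)$ be the supremum of $|g(t)-g(\xi)|/|t-\xi|$ over $|t|\le2r$, $t\ne\xi$. Let $M$ be the uncentred maximal function of $g'\mathbf 1_{(-\ell,\ell)}$. Splitting increments at $\pm\ell$ gives
\[
D(\xi)\le M(\xi)+\tau+\min\bigl(9,\,2\tau\ell/(\ell-|\xi|)\bigr).
\]
By the $L^2$ maximal inequality, $\int D^2\le C\int|g'|+C\tau\ell$. Hence
$\int(|g(0)|/\ell+D^2)\le C\int((g')^++\tau)$, and the corresponding pointwise inequality holds on a set of positive measure.

Let $\xi$ be a point of this set at which $g'$ and $\gamma'$ exist. Then $F'(x';v')$ exists. Since $\frac12\le\|\gamma'\|\le\frac32$ and $0\le\|\gamma'\|-\spr v{\gamma'}\le\theta^2$, we have $\bigl|g'(\xi)-\|\gamma'(\xi)\|\Gamma\bigr|\le3\theta^2$. Together with $|g'(\xi)|\le D(\xi)$ and $\Delta\le D(\xi)+6\theta$, this gives the result.
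\end{proof}

\begin{proof}[Proof of Example~\ref{holes}]
\emph{The set.} Let $L_i=o_i+\R e_i$, with $\|e_i\|=1$, enumerate the lines through two rational points, each line occurring infinitely often. For each such line $L$ fix a countable dense set $\mathcal N_L$ of its unit normals. Let $(\nu_{i,p})_{p\ge1}$ take every value in $\mathcal N_{L_i}$ infinitely often. Put $\kappa_i=2^{-i-3}$ and
\[
U_i=\bigcup_{p\ge1}\bigcup_{q\in\Z}B\bigl(o_i+4^{-p}(qe_i+\nu_{i,p}),\,\kappa_i4^{-p}\bigr),
\qquad E=\bigcap_j\bigcup_{i\ge j}U_i .
\]
For fixed $i$, the balls with the same centres and radii $4^{-p-1}$ are disjoint. Consider an arc $\gamma:[0,T]\to\R^n$ with $0<T\le1$ and $\frac12|s-t|\le\|\gamma(s)-\gamma(t)\|\le|s-t|$. If it meets a ball of $U_i$ with index $p$, it spends time at most $4\kappa_i4^{-p}$ in that ball, and at least $T4^{-p}/8$ in the enlarged ball. Hence $|\gamma^{-1}(U_i)|\le32\kappa_i$, and so $|\gamma^{-1}(E)|=0$. Every regular $C^1$ curve is a countable union of such arcs, so $E$ is purely unrectifiable.

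\emph{Typical points.} Let $f$ satisfy the hypothesis; we may assume $\Lip(f)\le1$. Let $L$ be one of our lines, with direction $e$. Consider the countably many closed sets
\[
A(u,b,\eta,r)=\{z\in L:|f(z+tu)-f(z)-bt|\le\eta t\text{ for }0<t<r\},
\]
where $u=\nu+\beta e$, $\nu\in\mathcal N_L$, and $\beta,b,\eta,r$ are rational with $\eta,r>0$. At each point of $L\setminus E$ the function $f$ has a derivative in a direction not parallel to $L$. So for every $\eta$ these sets cover $L\setminus E$. Therefore almost every $x\in L$ is \emph{typical}, by which we mean that for every $\eta$ it is a density point in $L$ of some $A(u,b,\eta,r)$.

Suppose $x$ is typical on $L_i$, $v=\pm e_i$, and $s=f'(x;v)$ exists. We claim that for any $\tau>0$ and $R\ge1$ there are arbitrarily small balls $B(y,\ell)$ of $U_i$ such that $\|y-x\|\le2\ell/\kappa_i$ and
\begin{equation}\label{transfer}
|f(y+tv)-f(y)-st|\le\tau\ell\qquad(|t|\le R\ell).
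\end{equation}
Indeed, let $x$ be a density point of $A=A(\nu+\beta e_i,b,\eta,r)$ with $\eta\le\kappa_i\tau/3$. Take a large $p$ with $\nu_{i,p}=\nu$, and put $\lambda=4^{-p}$ and $\ell=\kappa_i\lambda$. Let $y$ be a nearest centre to $x$ with index $p$. Then $\|y-x\|\le2\lambda$, and $y=z+\lambda(\nu+\beta e_i)$ with $z\in L_i$ and $\|z-x\|=O(\lambda)$. Uniformly for $|t|\le R\ell$, the point $z+tv$ is within $o(\lambda)$ of $A$, so
\[
|f(y+tv)-f(z+tv)-b\lambda|\le\eta\lambda+o(\lambda).
\]
Since $f(z+tv)-f(z)=st+o(\lambda)$, the claim follows.

\emph{The iteration.} A \emph{flag} is a pair $(x,v)$ with $\|v\|=1$ for which $f'(x;v)$ exists. We construct flags $(x_j,v_j)$, starting from an arbitrary one, together with auxiliary unit vectors $z_{j,p}$, $p\ge1$. Let $z_{1,p}=v_1$. When $v_{j+1}$ has been chosen, we say that $p$ is \emph{reset} if $\|v_{j+1}-z_{j,p}\|>2^{-p}$. In this case we put $z_{j+1,p}=v_{j+1}$, and otherwise $z_{j+1,p}=z_{j,p}$. Write $\tau_j=4^{-j}$ and
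\[
a_j=\sum_p2^{1-p}z_{j,p},\quad F_j=f+\spr{a_j}{\cdot},\quad
s_j=f'(x_j;v_j),\quad\sigma_j=F_j'(x_j;v_j).
\]
Choose $r_j>0$, with $r_j\le r_{j-1}/2$ if $j>1$, such that
\begin{equation}\label{tol}
|f(x_j+tv_j)-f(x_j)-s_jt|\le\tau_j|t|\qquad(|t|\le2r_j).
\end{equation}
Choose an open ball $B_j$ centred at $x_j$, of radius at most $\tau_jr_j$. We require its closure to lie in $B_{j-1}$ if $j>1$, and also in $\bigcup_{i\ge j}U_i$ if $x_j$ belongs to this set. For a flag $(x',v')$ put
\[
\Gamma_j=F_j'(x';v')-\sigma_j,\qquad
\Delta_j=\sup_{0<|t|\le r_j}\frac{|f(x'+tv_j)-f(x')-s_jt|}{|t|}.
\]
Call the flag \emph{admissible} if $x'\in B_j$ and $\Gamma_j^2+\Delta_j^2\le4K(\Gamma_j^++\tau_j)$. The flag $(x_j,v_j)$ itself is admissible. We choose an admissible $(x_{j+1},v_{j+1})$ by one of the following three rules, in which Lemma~\ref{mv} is used with $F_j$, $v_j$, $\sigma_j$, $r_j$ and $\tau=2\tau_j$.

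If $j\equiv1\pmod3$, we require that $x_{j+1}$ is typical on one of our lines and that $v_{j+1}$ is parallel to it. To achieve this, take a small $\ell$. Let $\gamma$ be affine on $[-\ell,\ell]$, with $\gamma(\pm\ell)$ rational points very close to $x_j\pm\ell v_j$, and let $\gamma'=v_j$ elsewhere. By \eqref{tol}, Lemma~\ref{mv} applies with $\theta^2\le\tau_j$. It gives admissible flags on a set of positive measure, so one of them has a typical point.

If $j\equiv2\pmod3$, then $x_j$ is typical on some $L_i$ with $i>j$, and we require that $x_{j+1}\in U_i$. Take a ball $B(y,\ell)\subset B_j$ of $U_i$ as in \eqref{transfer}, with $\tau_j$ in place of $\tau$ and $R=4/(\kappa_i\tau_j)$. Using \eqref{transfer} for $|t|\le R\ell$ and \eqref{tol} for $|t|\ge R\ell$, we get
\[
|f(y+tv_j)-f(y)-s_jt|\le2\tau_j|t|\qquad(\ell\le|t|\le2r_j).
\]
So Lemma~\ref{mv} with $\gamma(t)=y+tv_j$ and $\theta=0$ gives the required flag.

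If $j\equiv0\pmod3$, we require that $\Gamma_j$ is within $\tau_j$ of its supremum over all admissible flags.

\emph{The limit.} The points $x_j$ converge to some $x\in\bigcap_jB_j$, and $x\in E$ by the second rule. Let $\Gamma_j^*$ and $\Delta_j^*$ be the values of $\Gamma_j$ and $\Delta_j$ at $(x_{j+1},v_{j+1})$. Then
\[
\sigma_{j+1}-\sigma_j=\Gamma_j^*+\sum_{p\text{ reset}}2^{-p}\|v_{j+1}-z_{j,p}\|^2 .
\]
Here $|\sigma_j|\le3$, and $\Gamma_j^*\ge-2\sqrt{K\tau_j}$ by admissibility. It follows that $\sum_j|\Gamma_j^*|<\infty$, that $\sigma_j$ converges, and that each $p$ is reset only finitely often. So $v_j,a_j,\sigma_j,s_j$ have limits $v,a,\sigma,s$, and admissibility gives $\Delta_j^*\to0$. For $r_{j+1}\le|t|\le r_j$ we have $\|x-x_{j+1}\|\le\tau_{j+1}|t|$, so
\[
|f(x+tv_j)-f(x)-s_jt|\le(\Delta_j^*+2\tau_{j+1})|t| .
\]
Hence $f'(x;v)=s$.

Put $F=f+\spr a\cdot$ and $\Phi=F-\sigma\spr v\cdot$, so that $\Phi'(x;v)=0$. We finish by showing that $\Phi'(x)=0$. Otherwise there are $c\in(0,1)$ and arbitrarily small $y\ne0$ with $|\Phi(x+y)-\Phi(x)|\ge c\|y\|$. Let $\theta=c/(4K)$, and choose $r>0$ such that $|\Phi(x+tv)-\Phi(x)|\le\theta^2|t|$ for $|t|\le2r$. Given $j$ with $r_j\le r$, take such a $y$ so small that $\ell:=\|y\|/\theta<r$ and the curve
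\[
\gamma(t)=x+tv+(1-|t|/\ell)^+y
\]
maps $[-\ell,\ell]$ into $B_j$. Lemma~\ref{mv} with $b=\Phi(x)$ and $\tau=\theta^2$ gives a flag $(x',v')$ with $x'\in B_j$ and
\[
c\theta+\Gamma^2+\Delta^2\le K\Gamma^++c\theta/2 .
\]
Thus $\Gamma\ge2\theta^2$ and $\Gamma^2+\Delta^2\le K\Gamma$. At this flag $\Gamma_j=\Gamma+o(1)$ and $\Delta_j\le\Delta+o(1)$ as $j\to\infty$, and all four quantities are bounded. So for every large $j$ there is an admissible flag with $\Gamma_j\ge\theta^2$. By the third rule this contradicts $\Gamma_j^*\to0$.
\end{proof}

\begin{rmk}
By Lemma~\ref{mathe} the set in Example~\ref{holes} is uniformly purely unrectifiable, and hence cone unrectifiable in the sense of \cite{MP}. So $F_\sigma$ cannot be replaced by $G_\delta$ in \cite[Corollary~1.11]{MP}. The example also shows that the question of Maleva and Preiss has a negative answer if full differentiability is required outside the set.
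\end{rmk}

\end{document}
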